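# A class of high-order discontinuous Galerkin methods with provable strong convergence for the full Euler equations with large data of bounded variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add a saturated damping term to the Operator DG method of Wei and Shu and study the resulting semi-discrete schemes, of arbitrary degree $k$, for the one-dimensional Euler equations of an ideal gas with $\gamma\ge1.02$. For smooth solutions the new term is inactive and the error is $O(h^{k+1/2})$. For initial data of bounded variation and arbitrary size, we prove that numerical solutions which stay in a compact set of physical states converge strongly, along subsequences, to an entropy solution of bounded variation. Convergence persists until the total variation of that solution blows up. No bound on the variation of the numerical solutions and no regularity of the limit are assumed.

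## 1. Introduction

High-order shock-capturing methods are designed mainly for gas dynamics, and they are tested on flows with strong shocks, contact discontinuities and rarefaction waves. Their convergence theory covers much less. For scalar equations, discontinuous Galerkin (DG) methods [CS] satisfy a cell entropy inequality [JS], and they converge when a suitable viscosity is added [JJS, CG]. Wei and Shu [WS] recently introduced the Operator DG methods, which enforce prescribed entropy inequalities by damping the nonconstant modes, as in [LLS]. They proved strong convergence for strictly convex scalar laws under a uniform bound on the numerical solution, and left the case of systems open.

The two classical sources of compactness are not available for the full Euler equations. Compensated compactness applies to $2\times2$ systems [Di2, DCL], which have many more entropies. Uniform bounds on the total variation are known for the Glimm scheme and front tracking [Gl, Br], and for the semi-discrete upwind scheme with small data [Bi]. They can fail even for the Godunov scheme [BBJ]. Bounded entropy stable schemes are known to generate measure-valued or dissipative solutions [FKMT, LO], and strong convergence follows while a Lipschitz solution exists. To our knowledge, no conservative shock-capturing scheme, of any order, has been shown to converge strongly for the full Euler equations with general large data of bounded variation.

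This paper proves such a theorem for the Operator DG method with one additional term. The term vanishes where the solution varies by less than a threshold $\kappa$ across a cell, and its flux is at most of order $|\log\kappa|^{-1/2}$. The threshold is any sequence with $h\ll\kappa\ll1$. The use of a threshold is in the spirit of the TVB limiter [Sh], and the bounded flux resembles the total variation flow [ROF] and the saturating dissipation of [KR].

The results are as follows.

- **Accuracy.** For smooth solutions the additional term vanishes identically, and the $L^2$ error is $O(h^{k+1/2})$ (Theorem 3.1).
- **Strong convergence.** Let the initial data have finite total variation of any size, and let the numerical solutions stay in a compact set of states with positive density and pressure. Then a subsequence converges in $C_tL^p_x$ to a BV entropy solution. This holds on a time interval of positive length, and continues for as long as the variation of the limit stays bounded (Theorem 7.1).
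- **Convergence of the whole family.** No subsequence is needed if the BV solution is unique. In particular, none is needed for shock tube problems of any strength before their waves interact (Corollary 7.2).

The boundedness hypothesis is the analogue of the one in [WS], and we do not remove it.

Our proof uses relative entropy [Da, Di1] with weights and shifts [LV, KV, Kr, GKV]. Chen, Krupa and Vasseur [CKV] combined this method with a front tracking algorithm whose shocks follow the shifts. Their approach was extended to the full Euler system with small BV data in [CV, CFK], to large isothermal data in [Ch], and to barotropic Navier–Stokes limits with small data in [CKaV]. The inviscid results concern exact solutions that have strong traces along Lipschitz curves. Nothing of this kind is known for the weak limit of a scheme.

We obtain the shifts by a different argument. The damping bounds the variation of the steep part of the solution by $O(|\log\kappa|^{1/2})$, which is too weak for Helly's theorem. However, there are about $|\log\kappa|/\log|\log\kappa|$ well separated length scales between $h$ and $h/\sqrt\kappa$. By counting, there is one scale at which the numerical solution looks like a single exact discontinuity, at every point and for most times. The shifts are built at that scale and then concatenated.

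We then construct the weighted front tracking comparison near a Riemann solution of arbitrary strength. The restriction on $\gamma$ enters only here. It ensures the finiteness condition of Schochet [Sc] and Lewicka [Le], which prevents weak waves from being amplified by repeated reflection.

Section 2 defines the scheme and Section 3 proves the error estimate. Section 4 selects the scale, Section 5 constructs the shifts, and Section 6 treats front tracking. Strong convergence is proved in Section 7, and Section 8 contains concluding remarks.

## 2. The Operator DG method with saturated damping

Consider on a periodic interval $I$ the Euler equations
$$
U_t+f(U)_x=0,\qquad U=(\rho,\rho u,\rho E),\qquad f(U)=(\rho u,\ \rho u^2+p,\ \rho Eu+pu). \tag{2.1}
$$
Here $v=1/\rho$, $e=E-u^2/2$, $p=(\gamma-1)\rho e$ and $s=\log(ev^{\gamma-1})$, so that the temperature is $\theta=e$. The entropy pair is $(\eta,q)=(-\rho s,-\rho us)$, and $\psi=\eta'\cdot f-q$. The entropy $\eta$ is strictly convex on the convex set $\Omega=\{\rho>0,\ e>0\}$. An *entropy solution* is a weak solution with values in a compact subset of $\Omega$ that satisfies $\eta(U)_t+q(U)_x\le0$. Constants $C$ are independent of $h$.

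Let $I_j=[x_{j-\frac12},x_{j+\frac12}]$ be the cells of a quasi-uniform mesh, with lengths $h_j\le h$. Let $\mathbb V^k$ be the space of $\mathbb R^3$-valued piecewise polynomials of degree at most $k$, and let $\pi$ be the $L^2$-projection onto it. For $U_h\in\mathbb V^k$ we write $\overline U_j$ for the cell average, $[U]=U^+-U^-$ for the jump at an interface, and
$$\omega_j=h_j^{-1/2}\|U_h-\overline U_j\|_{L^2(I_j)}.$$

Let $\hat f^0$ be a consistent, locally Lipschitz flux such that, on each compact subset of $\Omega$,
$$
[\psi]-\hat f^0\cdot[\eta']\ge C^{-1}|[U]|^2. \tag{2.2}
$$
Any locally Lipschitz entropy stable flux in the sense of [CSh] has this property after a positive multiple of $[U]$ is subtracted.

Choose $\kappa=\kappa_h\in(0,1)$ with $\kappa\to0$ and $\kappa/h\to\infty$, and set
$$
\ell=\log\frac1\kappa,\qquad \delta=\ell^{-1/2},\qquad \beta(r)=\delta\,\frac{(r-\kappa)_+}{r^2},\qquad\beta(0)=0 .
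$$
Thus $r\beta(r)\le\delta$ and $r^2\beta(r)=\delta(r-\kappa)_+$. The numerical flux is $\hat f=\hat f^0-\beta(|[U]|)[U]$. Put
$$
G^+_{j-\frac12}=\hat f_{j-\frac12}-f(U^+_{j-\frac12}),\qquad G^-_{j+\frac12}=f(U^-_{j+\frac12})-\hat f_{j+\frac12},
$$
$$
N_j=h_j^{1/2}\|(1-\pi)f(U_h)_x\|_{L^2(I_j)}+|G^+_{j-\frac12}|+|G^-_{j+\frac12}|.
$$

Let $M_j$ be the maximum of $|\nabla^3\eta|$, and $m_j$ the minimum of the least eigenvalue of $\nabla^2\eta$, over the convex hull of $U_h(I_j)$. Taylor expansion at $\overline U_j$ and equivalence of norms on polynomials give a constant $C_k$ such that
$$
\|(1-\pi)\eta'(U_h)\|_{L^\infty(I_j)}\le C_kM_j\omega_j^2. \tag{2.3}
$$
Define $B_j=C_kM_jN_j/(m_jh_j)$. The scheme is: seek $U_h(t)\in\mathbb V^k$ such that, for all $\Phi\in\mathbb V^k$,
$$
\begin{aligned}
\int_{I_j}\partial_tU_h\cdot\Phi={}&-\int_{I_j}f(U_h)_x\cdot\Phi+G^+_{j-\frac12}\cdot\Phi^+_{j-\frac12}+G^-_{j+\frac12}\cdot\Phi^-_{j+\frac12}\\
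&-\Big(B_j+\frac{\beta(\omega_j)}{h_j}\Big)\int_{I_j}(U_h-\overline U_j)\cdot\Phi .
\end{aligned}\tag{Scheme S}
$$
It is local and conservative. For $\beta=0$ it is Scheme B′ of [WS], up to the value of $C_k$. The next proof follows theirs.

**Theorem 2.1 (Local entropy inequality).** *Suppose that $U_h$ takes values in a compact subset of $\Omega$. Put $\hat q^\pm=\eta'(U^\pm)\cdot\hat f-\psi(U^\pm)$. Then*
$$
\frac{d}{dt}\int_{I_j}\eta(U_h)+\hat q^-_{j+\frac12}-\hat q^-_{j-\frac12}\le-\frac\delta C\Big((\omega_j-\kappa)_++(|[U]_{j-\frac12}|-\kappa)_+\Big). \tag{2.4}
$$

*Proof.* Let $Z$ be smooth on $I_j$ and take $\Phi=\pi Z$. We find that (Scheme S) holds with $\Phi$ replaced by $Z$, after adding to its right-hand side a term $\mathcal T_j(Z)$ with
$$
|\mathcal T_j(Z)|\le N_j\|(1-\pi)Z\|_{L^\infty(I_j)}. \tag{2.5}
$$
For $Z=\eta'(U_h)$, the first three terms on the right add up to $\hat q^+_{j-\frac12}-\hat q^-_{j+\frac12}$. Moreover,
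$$\int_{I_j}(U_h-\overline U_j)\cdot Z\ge m_jh_j\omega_j^2 .$$
By (2.3) and (2.5), the term with $B_j$ absorbs $\mathcal T_j(Z)$. The term with $\beta$ contributes at most $-m_j\delta(\omega_j-\kappa)_+$. Finally,
$$
\hat q^--\hat q^+=[\psi]-\hat f\cdot[\eta']\ge C^{-1}\big(|[U]|^2+\delta(|[U]|-\kappa)_+\big). \qquad\square\tag{2.6}
$$

The convergence proof uses only the following properties.

**Definition 2.2.** Let $\kappa$ and $\ell$ be as above. A family $U_h\in C([0,T];L^1(I))$ with values in a fixed compact subset of $\Omega$ is *admissible* if there are functions $F_h,F^0_h$ and nonnegative measures $\mu_{h,t}$, measurable in $t$, with the following properties.

- **(A1)** In distributions, $\partial_tU_h+\partial_x(f(U_h)+F_h)=0$ and $\partial_t\eta(U_h)+\partial_x(q(U_h)+F^0_h)\le0$.
- **(A2)** Uniformly in $(t,x)$, $\ |F_h|+|F^0_h|\le C\operatorname{osc}_{[x-Ch,\,x+Ch]}U_h(t)+o(1)$.
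- **(A3)** For every interval $J$, $\ \operatorname{TV}(U_h(t);J)\le C\kappa(1+|J|/h)+\mu_{h,t}(J)$. Moreover, $\int_0^T\mu_{h,t}(I)\,dt\le C\ell^{1/2}$.

**Lemma 2.3.** *Solutions of (Scheme S) that stay in a fixed compact subset of $\Omega$ form an admissible family.*

*Proof.* Let $J_j=|[U]_{j-\frac12}|+|[U]_{j+\frac12}|$. Since $r\beta(r)\le\delta$, inverse inequalities give $|\partial_tU_h|\le C(\omega_j+J_j+\delta)/h$ on $I_j$. For $x\in I_j$ define
$$
f(U_h)+F_h=\hat f_{j-\frac12}-\int_{x_{j-\frac12}}^x\partial_tU_h,\qquad q(U_h)+F^0_h=\hat q^-_{j-\frac12}-\int_{x_{j-\frac12}}^x\partial_t\eta(U_h).
$$
The first function is continuous by conservation. The second has nonpositive jumps by (2.4). This proves (A1), and (A2) follows from the bound on $\partial_tU_h$.

For (A3), let $\mu_{h,t}$ consist of the masses $C(\omega_j-\kappa)_+$, spread uniformly over $I_j$, and the point masses $(|[U]|-\kappa)_+$ at the interfaces. Summing (2.4) over $j$ and integrating in time bounds their total by $C/\delta$. $\square$

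## 3. Error estimates for smooth solutions

The order below is the one obtained for general fluxes in [WS] for scalar laws, and in [ZS] for the classical DG method applied to symmetrizable systems.

**Theorem 3.1.** *Let $k\ge1$, let $\tilde U$ be a smooth solution of (2.1) on $[0,T]$ with values in $\Omega$, and let $U_h(0)=\pi\tilde U(0)$. For small $h$, the solution of (Scheme S) exists on $[0,T]$, the terms containing $\beta$ vanish identically, and*
$$\max_{0\le t\le T}\|U_h(t)-\tilde U(t)\|_{L^2(I)}\le Ch^{k+1/2}.$$

*Proof.* Put $\xi=U_h-\pi\tilde U$, $\xi_j=\|\xi\|_{L^\infty(I_j)}$ and $a_h=\sqrt{h\kappa}$. Then $h\ll a_h\ll\kappa$ and $a_h^2\le h$. We work on a time interval on which $\max_j\xi_j\le a_h$. There $\omega_j+J_j\le Ca_h<\kappa$, so the terms with $\beta$ vanish.

Set $\varrho_j=h^{k+1}+a_h\xi_j$, so that
$$\sum_j\varrho_j^2\le C\big(h^{2k+1}+\|\xi\|_{L^2}^2\big).$$
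For a smooth function $\mathcal G$, let $P$ be the sum of $\mathcal G'(\overline U_j)\xi$ and the Taylor polynomial of degree $k$ of $\mathcal G(\pi\tilde U)$ on $I_j$. Then
$$|\mathcal G(U_h)-P|+h\,|(\mathcal G(U_h)-P)_x|\le C\varrho_j\quad\text{on }I_j .$$
Apply this to $\mathcal G=f$ and $\mathcal G=\eta'$. With $V=\eta'(\tilde U)$ and $Z=\eta'(U_h)-V$, we obtain
$$
N_j+hB_j\le C(\varrho_j+J_j),\qquad |(1-\pi)Z|\le C\varrho_j,\qquad \Big|\int_{I_j}(U_h-\overline U_j)\cdot Z\Big|\le Ch\varrho_j .
$$

Use this $Z$ as in (2.5) and sum over $j$. By (2.6),
$$
\int_I\partial_tU_h\cdot Z\le-\int_If(U_h)\cdot V_x-C^{-1}\sum_jJ_j^2+C\sum_j\varrho_j(\varrho_j+J_j).
$$
Let $\mathcal H=\int_I\big(\eta(U_h)-\eta(\tilde U)-V\cdot(U_h-\tilde U)\big)$. Since $V_t=-f'(\tilde U)^TV_x$ and $\int_If(\tilde U)\cdot V_x=0$, we get
$$
\mathcal H'\le-\int_IV_x\cdot\big(f(U_h)-f(\tilde U)-f'(\tilde U)(U_h-\tilde U)\big)+C\sum_j\varrho_j^2\le C\mathcal H+Ch^{2k+1}.
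$$
Gronwall's inequality gives the error bound. It also gives $\xi_j\le Ch^k\ll a_h$, so the time interval extends to $[0,T]$. $\square$

## 4. Mass coordinates and the selection of a scale

From now on $U_h$ is an admissible family, extended periodically to $x\in\mathbb R$, and $U_h(0)\to U_0\in BV(I)$ in $L^1(I)$.

### 4.1. The weak limit in mass coordinates

Write the first equation of (A1) as $\partial_t\rho_h+\partial_xm_h=0$. Define $y_h$ by
$$\partial_xy_h=\rho_h,\qquad \partial_ty_h=-m_h,\qquad y_h(0,0)=0 .$$
The maps $(t,x)\mapsto(t,y_h)$ are uniformly bi-Lipschitz. As in [Wa], changing variables in the weak formulation turns $\partial_tA+\partial_xB\le0$ into
$$\partial_t(A/\rho_h)+\partial_y(B-Am_h/\rho_h)\le0 .$$
Apply this to (A1) and to the pair $(A,B)=(1,0)$. With $W=(v,u,E)$ and $g(W)=(-u,p,pu)$, we obtain
$$
\partial_tW_h+\partial_y\big(g(W_h)+F_h\big)=0,\qquad -\partial_ts(W_h)+\partial_yF^0_h\le0. \tag{4.1}
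$$
The new residuals, denoted by the same letters, are bounded by a multiple of the old ones. Hence (A2) and (A3) hold for $W_h$ in the variable $y$. In particular, the residuals are bounded, and their $L^1$ norm over a period is $O(\kappa+h\ell^{1/2})+o(1)\to0$.

The values of $W_h$ lie in a compact convex set $\mathcal K_0\subset\{v>0,\ e>0\}$, on which $s$ is strictly concave. The characteristic speeds of $W_t+g(W)_y=0$ are $-c,0,c$, where $c=\sqrt{\gamma p/v}$.

Fix a subsequence along which $y_h$ converges locally uniformly and $W_h$ generates a Young measure. We denote averages against this measure by $\langle\cdot\rangle$. Then $W_h(0)$ converges in $L^1_{\rm loc}$ to a periodic function $W_0\in BV_{\rm loc}$.

By (4.1), $\langle W\rangle$ is weak-$*$ continuous in time and $\langle s\rangle$ is nondecreasing in time. We take $\langle s\rangle(t)$ to be weak-$*$ right continuous on $[0,T)$. By concavity, $\langle s\rangle\le s(\langle W\rangle)$ at every time.

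We call $t$ a *regular time* if
$$\langle s\rangle(t)=s(\langle W\rangle(t))\qquad\text{and}\qquad\langle W\rangle(t)\in BV_{\rm loc}.$$
The time $0$ is regular, because (4.1) gives $\langle W\rangle(0)=W_0$ and $\langle s\rangle(0)\ge s(W_0)$.

### 4.2. A scale with at most one jump

**Lemma 4.1.** *There are numbers $r=r_h$, with $r\to0$ and $r/h\to\infty$, and sets $\mathcal B_h\subset[0,T]$, with $|\mathcal B_h|\to0$, that have the following property. If $t\notin\mathcal B_h$, then every interval of length $\ell r$ contains a subinterval of length at most $r/\ell$, on each side of which the oscillation of $W_h(t)$ is $o(1)$. The bound is uniform in $t$ and in the interval.*

*Proof.* Outside a set of times of measure $O(\ell^{-1/8})$, the mass of $\mu_{h,t}$ over a period is at most $\ell^{5/8}$. For these times, mark the origin and the points at which the cumulative mass reaches the multiples of $\ell^{-1/8}$, and repeat the marks periodically. There are at most $n=\ell^{3/4}+1$ marks per period. Each open gap between consecutive marks has mass at most $\ell^{-1/8}$.

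Consider the scales
$$r_i=h\ell^{4i},\qquad 1\le i\le i_*=\lfloor\ell/(8\log\ell)\rfloor .$$
They satisfy $r_i\le h\kappa^{-1/2}$, and the intervals $[r_i\ell^{-2},r_i\ell^2)$ are disjoint. At any given time, at most $n$ of these intervals contain the length of a gap. Hence there is an index $i$ whose interval contains a gap length only on a set of times of measure at most $Tn/i_*\to0$. Take $r=r_i$, and let $\mathcal B_h$ be the union of the two exceptional sets. Note that $\ell^2r\le\ell^2\kappa^{1/2}\to0$.

Let $t\notin\mathcal B_h$ and consider an interval of length $\ell r$. Consecutive marks in it are closer than $r\ell^2$, and therefore closer than $r\ell^{-2}$. So all its marks lie in a subinterval of length at most $nr\ell^{-2}\le r/\ell$. By (A3), the variation on each side of this subinterval is at most $C\ell\kappa^{1/2}+\ell^{-1/8}$. $\square$

A *planar wave* is an entropy solution of $W_t+g(W)_y=0$ that is either constant or consists of two constant states separated by a straight line. In the second case it is a 1-shock, a contact discontinuity or a 3-shock.

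**Lemma 4.2.** *Let $[t_h,t_h+r]\subset[0,T]$ satisfy $|\mathcal B_h\cap[t_h,t_h+r]|=o(r)$, and let $z_h\in\mathbb R$. Along a subsequence, the functions*
$$\widetilde W_h(t,y)=W_h(t_h+rt,\ z_h+ry)$$
*converge in $L^1_{\rm loc}([0,1]\times\mathbb R)$ to a planar wave with values in $\mathcal K_0$. The rescaled residuals converge to zero in the same space.*

*Proof.* The fluxes in (4.1) are bounded. So, along a subsequence, $\widetilde W_h(t)\rightharpoonup\widetilde W(t)$ for every $t$, and $\widetilde W$ is weakly continuous in time. After a further extraction, almost every $t$ corresponds to a time outside $\mathcal B_h$ for all small $h$.

Let $\mathcal S$ be the set of $\mathcal K_0$-valued step functions with at most one jump. It is compact in $L^1_{\rm loc}$. By Lemma 4.1, for almost every $t$ the distance from $\widetilde W_h(t)$ to $\mathcal S$ tends to zero. Hence the convergence is strong and $\widetilde W\in C([0,1];\mathcal S)$. The residuals tend to zero by (A2), Lemma 4.1 and $h/r\to0$. Thus $\widetilde W$ is an entropy solution.

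If $\widetilde W(t)$ never has a jump, the equation makes $\widetilde W$ constant. Suppose that $\widetilde W(t_1)$ has a jump at $y_1$. For $t$ near $t_1$, the jump stays in $(y_1-1,y_1+1)$. Outside this interval $\widetilde W$ is locally independent of $y$, so the two states are independent of $t$. Conservation then gives the jump a constant speed. The set of times at which $\widetilde W$ equals this planar wave is open and closed. $\square$

## 5. Relative entropy and shifts for shocks of arbitrary strength

The relative entropy, multiplied by $\bar\theta$, and its flux are
$$
H(W|\bar W)=\tfrac12(u-\bar u)^2+e-\bar e+\bar p(v-\bar v)-\bar\theta(s-\bar s),\qquad Q(W|\bar W)=(p-\bar p)(u-\bar u).
$$
The function $H+\bar\theta s$ is affine in $W$. Consequently,
$$
\langle H(W|\bar W)\rangle=H(\langle W\rangle|\bar W)+\bar\theta\big(s(\langle W\rangle)-\langle s\rangle\big). \tag{5.1}
$$
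For constant $\bar W$, (4.1) gives $\partial_t\langle H\rangle+\partial_y\langle Q\rangle\le0$. The same inequality holds for $W_h$, with a combination of the residuals added to $Q$.

Let $\mathcal K\supset\mathcal K_0$ be any compact convex set of states. On $\mathcal K\times\mathcal K$, $H$ is comparable to $|W-\bar W|^2$. Put $c_0=\min_{\mathcal K}c$, and fix $\Lambda>\max_{\mathcal K}c$ so large that $|Q|\le\frac12\Lambda H$ there.

Given $W_L,W_R\in\mathcal K$ and a ratio $a>0$, write $H_L=H(\cdot|W_L)$, and define $H_R,Q_L,Q_R$ in the same way. Set
$$
\mathcal L(W,\lambda)=Q_L-\lambda H_L,\qquad \mathcal R(W,\lambda)=Q_R-\lambda H_R,
$$
$$
D(W_-,W_+,\lambda)=a\mathcal R(W_+,\lambda)-\mathcal L(W_-,\lambda).
$$
For a Lipschitz curve $y=Y(t)$, define the distribution
$$
\mathcal P_Y=\partial_t\big(\mathbf 1_{y<Y}\langle H_L\rangle+a\mathbf 1_{y>Y}\langle H_R\rangle\big)+\partial_y\big(\mathbf 1_{y<Y}\langle Q_L\rangle+a\mathbf 1_{y>Y}\langle Q_R\rangle\big).
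$$
Replace $\mathbf 1_{y>Y}$ by a smooth increasing function of $y-Y(t)$ and pass to the limit. This gives
$$
\mathcal P_Y\le\Big(\max_{W\in\mathcal K_0}D(W,W,\dot Y)\Big)\,dt|_Y, \tag{5.2}
$$
where $dt|_Y$ is the measure $\phi\mapsto\int\phi(t,Y(t))\,dt$. This bound suffices for all fronts other than shocks.

**Lemma 5.1.** *Let $a=1$ and $W\in\mathcal K_0$.*

1. *For any $W_L,W_R$, we have $D(W,W,0)\le C(|p_R-p_L|+|u_R-u_L|)$.*
2. *If $W_L,W_R$ are the left and right states of a rarefaction wave in $\mathcal K$, and $\lambda$ is its characteristic speed at $W_L$, then $D(W,W,\lambda)\le C|W_R-W_L|^2$.*

*Proof.* The first claim follows from the formula for $Q$. For the second, parametrize the wave from left to right by $\bar W$, with characteristic speed $\bar\lambda$. Then $\bar s'=0$, $\bar u'>0$, $\bar\lambda\bar v'=-\bar u'$ and $\bar\lambda\bar u'=\bar p'$. Using $\theta_v=-p_s$, we find
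$$
Q(W|\bar W)'-\bar\lambda H(W|\bar W)'=-\bar u'\big(p-\bar p-\bar p_v(v-\bar v)-\bar p_s(s-\bar s)\big).
$$
This is nonpositive, because $p=(\gamma-1)\exp(s-\gamma\log v)$ is convex in $(v,s)$. Integrate along the wave. Replacing $\bar\lambda$ by $\lambda$ costs $O(|W_R-W_L|^2)$. $\square$

We now consider 1-shocks. The reflection $(y,u)\mapsto(-y,-u)$ gives the corresponding statements for 3-shocks.

Let $S_W(\tau)$ be the state on the 1-Hugoniot curve of $W$ with $c(S_W(\tau))-c(W)=\tau$, and let $\lambda_W(\tau)$ be the shock speed. These functions are smooth, and the admissible shocks are those with $\tau>0$. For $\tau\ge0$ we have $\lambda_W'<0$. The quantities $p$ and $1/v$ increase along the curve with positive derivative, and $s$ increases. These facts and Lax's expansions for weak shocks can be found in [Da].

Let $W_R=S_{W_L}(\sigma)$ with $\sigma>0$. Define
$$
\Pi=\{W\in\mathcal K: D(W,W,-\Lambda)>0\}.
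$$
We say that the shock is *contractive with ratio $a$* if
$$
D\big(W,S_W(\tau),\lambda_W(\tau)\big)\le0\quad\text{whenever } W\in\Pi,\ \tau\ge0,\ S_W(\tau)\in\mathcal K. \tag{5.3}
$$
Inequalities of this type are due to [LV, KV] for a fixed shock, and to [GKV] for weak shocks with $1-a$ proportional to $\sigma$. We prove the uniform version that we need.

**Lemma 5.2.** *Consider 1-shocks with states in $\mathcal K$.*

1. *There are $K,\sigma_0>0$ such that every shock with $\sigma\le\sigma_0$ is contractive with ratio $(1+K\sigma)^{-1}$.*
2. *For each $\sigma_1>0$ there is $a_*\in(0,1)$ such that every shock with $\sigma\ge\sigma_1$ is contractive with ratio $a_*$.*

*Proof.* Write $W_+=S_W(\tau)$, $\lambda=\lambda_W(\tau)$, $\lambda_L=-c(W_L)$ and $d=\tau-\sigma$. We use coordinates $w=(z,\zeta)$ for $W$, where $z=c(W_L)-c(W)$ and $\zeta\in\mathbb R^2$ is the deviation of the two 1-Riemann invariants from their values at $W_L$.

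The Hessian of $Q_L-\lambda_LH_L$ at $W_L$ is $\nabla^2H_L\,(g'-\lambda_L)$. It is positive semidefinite, and its kernel is the first characteristic direction. Along the curve $\zeta=0$ we have $dQ_L=(\lambda_L+z)\,dH_L$. Hence, for some $b>0$ depending smoothly on $W_L$ and some positive definite form $\mathcal A$,
$$
\begin{aligned}
H_L&=\tfrac b2z^2+O(|\zeta||w|+|z|^3),\\
Q_L-\lambda_LH_L&=\mathcal A(\zeta)+\tfrac b3z^3+O(|\zeta||w|^2+z^4).
\end{aligned}\tag{5.4}
$$
The Rankine–Hugoniot conditions give
$$
\mathcal L(W_+,\lambda)-\mathcal L(W,\lambda)=\theta_L\lambda\big(s(W_+)-s(W)\big), \tag{5.5}
$$
and the same identity holds for $\mathcal R$ with $\theta_R$.

*Step 1: the set $\Pi$ for a weak shock.* Let $a=(1+K\sigma)^{-1}$ with $K\sigma\le1\le K$. In Steps 1 to 3, the constants do not depend on $K$. Write $\mathcal L(W,-\Lambda)=\mathcal C(w,w)+O(|w|^3)$, where $\mathcal C$ is a positive definite form, and let $\mathbf e=(1,0,0)$. The coordinates of $W_R$ are $-\sigma\mathbf e+O(\sigma^3)$. Therefore
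$$
\mathcal R(W,-\Lambda)-\mathcal L(W,-\Lambda)=2\sigma\,\mathcal C(w,\mathbf e)+O(\sigma|w|^2+\sigma^2).
$$
On $\Pi$, the left-hand side exceeds $K\sigma\mathcal L(W,-\Lambda)\ge C^{-1}K\sigma|w|^2$. This first gives $K|w|\le C$. It then gives
$$\mathcal C(Kw,Kw)\le2\,\mathcal C(Kw,\mathbf e)+C(K^{-1}+K\sigma).$$
Hence $(Kz)^2-2Kz\le C(K|\zeta|+K^{-1}+K\sigma)$. We conclude that, on $\Pi$,
$$
K|w|\le C,\qquad \operatorname{dist}(Kz,[0,2])\le C(K|\zeta|+K^{-1}+K\sigma). \tag{5.6}
$$

*Step 2: expansion for small $\tau$.* Put $\xi=(z,\zeta,d)$, $\bar z=z-d/2$ and
$$\mathcal E(\xi,\sigma)=\mathcal R(W_+,\lambda)-\mathcal L(W,\lambda).$$
This function is smooth near the origin. For every $\sigma$, it vanishes at $\xi=0$ together with its $\xi$-gradient.

We compute its cubic Taylor polynomial on $\zeta=0$. Lax's expansions show that the Riemann invariants change only at third order across a shock, and that $\lambda-\lambda_L=\bar z-\sigma/2+O(\tau^2)$. Apply (5.4) at $W_L$ and at $W_R$. The polynomial is
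$$
\begin{aligned}
&b\Big(\frac{(z-d)^3}3-\Big(\bar z+\frac\sigma2\Big)\frac{(z-d)^2}2-\frac{z^3}3+\Big(\bar z-\frac\sigma2\Big)\frac{z^2}2\Big)\\
&\qquad=-b\Big(\frac{d^3}{12}+\frac{\sigma\bar z^2}2+\frac{\sigma d^2}8\Big).
\end{aligned}
$$
By (5.5), $\mathcal E(\xi,0)$ is $d^3$ times a smooth function, which must equal $-b/12$ at $\xi=0$. The quotient $(\mathcal E(\xi,\sigma)-\mathcal E(\xi,0))/\sigma$ is smooth and vanishes to second order at $\xi=0$. Since $d\ge-\sigma$, it follows that, for small $|\xi|+\sigma$,
$$
\frac{\mathcal E}\sigma\le-b\Big(\frac{\bar z^2}2+\frac{d^2}{24}\Big)+C|\zeta||\xi|+C(|\xi|+\sigma)|\xi|^2. \tag{5.7}
$$

*Step 3: conclusion for weak shocks.* We have $D=a(\mathcal E-K\sigma\mathcal L(W,\lambda))$. From (5.4) and $\lambda-\lambda_L=\bar z+O(\sigma+d^2)$,
$$
-\mathcal L(W,\lambda)\le-\mathcal A(\zeta)+bz^2\Big(\frac{\bar z}2-\frac z3\Big)+C|w|\big(|\zeta||\xi|+|\xi|^3\big)+C\sigma|w|^2 .
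$$
Multiply by $K$, and use (5.6) and the inequality $z(\bar z/2-z/3)\le3\bar z^2/16$. Adding (5.7), we get
$$
\frac D{a\sigma}\le-b\Big(\frac{\bar z^2}8+\frac{d^2}{24}\Big)-K\mathcal A(\zeta)+C|\zeta||\xi|+C\big(|\xi|+K^{-1}+K\sigma\big)|\xi|^2 .
$$
For $\tau\le\tau_0$ we have $|\xi|\le C(\tau_0+K^{-1}+\sigma)$. Choose $\tau_0$ small, then $K$ large, and then $\sigma_0$ so that $K\sigma_0$ is small. The right-hand side is then nonpositive.

For $\tau\ge\tau_0$, (5.5) gives $D\le-C^{-1}\tau_0^3+CK\sigma$. This is negative after $\sigma_0$ is reduced.

*Step 4: strong shocks.* On $\Pi$ we have $|w|^2\le Ca$. First take $W=W_L$, and put
$$\mathcal N(\tau)=\frac{H(W_L|W_+)}{\theta(W_+)}.$$
The Hugoniot relation gives
$$
\mathcal N=s_+-s_L+(\gamma-1)\Big(1-\frac{p_L}{p_+}\Big)\Big(\frac{v_L}{v_+}-1\Big),
$$
so $\mathcal N'>0$ for $\tau>0$. Differentiating the Rankine–Hugoniot conditions gives Lax's identity $(\lambda(s_+-s_L))'=\lambda'\mathcal N$. By (5.5) for $\mathcal R$,
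$$
\frac{d}{d\tau}\mathcal R(W_+,\lambda)=\theta_R\lambda'(\tau)\big(\mathcal N(\tau)-\mathcal N(\sigma)\big).
$$
As $\mathcal R(W_+,\lambda)=0$ at $\tau=\sigma$, we obtain $\mathcal R(W_+,\lambda)\le-C^{-1}d^2$. The constant is uniform for $\sigma\ge\sigma_1$.

As a function of $(w,d)$, $\mathcal R(W_+,\lambda)$ vanishes with its gradient at the origin. Hence, for general small $w$,
$$\mathcal R(W_+,\lambda)\le-C^{-1}d^2+C|w|^2 .$$
By (5.4) and $\lambda_L-\lambda\ge C^{-1}\tau-C|w|$, we also have $\mathcal L(W,\lambda)\ge C^{-1}\tau|w|^2-C|w|^3$.

If $\tau\ge\sigma/2$, these bounds give $D\le(Ca+Ca^{1/2}-C^{-1})|w|^2$. If $\tau\le\sigma/2$, they give $D\le-C^{-1}a+Ca^{3/2}$. Both are nonpositive for small $a$. $\square$

The following proposition takes the place of the strong trace hypothesis.

**Proposition 5.3 (Existence of shifts).** *Let the 1-shock $(W_L,W_R)$ be contractive with ratio $a$, and let $(t_0,y_0)\in[0,T)\times\mathbb R$. There is a Lipschitz curve $Y$ with $Y(t_0)=y_0$ and $-\Lambda\le\dot Y\le-c_0$, such that $\mathcal P_Y\le0$ on $(t_0,T)\times\mathbb R$.*

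*Proof.* All curves in this proof have slopes in $[-\Lambda,-c_0]$.

*Step 1: planar waves.* Suppose that the Young measure is replaced by a planar wave with values in $\mathcal K_0$. In a constant state $W$, let the curve move with speed $-\Lambda$ if $W\notin\Pi$, and with speed $-c(W)$ if $W\in\Pi$. Then $D\le0$ along it, by the definition of $\Pi$ or by (5.3) with $\tau=0$.

Suppose the curve meets the discontinuity, and let $W_-$ be the left state. If the discontinuity is a 1-shock and $W_-\in\Pi$, the curve follows it, and $D\le0$ by (5.3). In every other case, the speed assigned to $W_-$ is smaller than that of the discontinuity. The curve then enters the left state and stays there. So from any starting point there is a polygonal curve with $\mathcal P_Y\le0$.

*Step 2: one time step of length $r$.* Define $\mathcal P^h_Y$ as $\mathcal P_Y$, but with $W_h$ in place of the Young measure and with the residuals included in the fluxes. The proof of (5.2) gives
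$$\mathcal P^h_Y\le C\,dt|_Y. \tag{5.8}$$

Fix $\varepsilon>0$ and a function $\chi\in C_c^\infty((0,1)\times\mathbb R)$ with $0\le\chi\le1$ and $\chi=1$ on $[\varepsilon,1-\varepsilon]\times[-\Lambda,0]$. Put $t_i=t_0+ir$. Call a step $[t_i,t_{i+1}]\subset[0,T]$ *good* if $\mathcal B_h$ occupies at most a fraction $|\mathcal B_h|^{1/2}$ of it. The other steps have total length at most $|\mathcal B_h|^{1/2}$.

We claim that for small $h$, for every good step and every point $y_i$, there is a curve starting from $(t_i,y_i)$ such that
$$
\mathcal P^h_Y(\chi_i)\le\varepsilon r,\qquad \chi_i(t,y)=\chi\Big(\frac{t-t_i}r,\frac{y-y_i}r\Big). \tag{5.9}
$$
Otherwise, apply Lemma 4.2 to a sequence of steps and points at which this fails. Take the curve of Step 1 for the limiting planar wave, and scale it back. By strong convergence, $r^{-1}\mathcal P^h_Y(\chi_i)$ has a nonpositive limit, which is a contradiction.

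*Step 3: concatenation.* Build $Y_h$ from $(t_0,y_0)$ by using (5.9) on the good steps and the slope $-\Lambda$ elsewhere. For a test function $\phi\ge0$, write
$$
\phi=\phi\Big(1-\sum_i\chi_i\Big)+\sum_i\phi(t_i,y_i)\chi_i+\sum_i\big(\phi-\phi(t_i,y_i)\big)\chi_i ,
$$
where the sums run over the good steps.

By (5.8), the first part contributes at most $C\|\phi\|_\infty(\varepsilon+|\mathcal B_h|^{1/2}+r)$ to $\mathcal P^h_{Y_h}(\phi)$. By (5.9), the second contributes at most $\varepsilon T\|\phi\|_\infty$. Each term of the third part has a bounded gradient and is supported on a set of area $O(r^2)$. The third part therefore contributes $O(r)$ for fixed $\varepsilon$ and $\phi$.

Along a subsequence, $Y_h$ converges uniformly to a curve $Y^\varepsilon$. The indicator functions then converge strongly, and so $\mathcal P_{Y^\varepsilon}(\phi)\le C\varepsilon\|\phi\|_\infty$ for all $\phi\ge0$. Any uniform limit of $Y^\varepsilon$ as $\varepsilon\to0$ has the required properties. $\square$

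## 6. Front tracking near a large Riemann solution

In this section $\gamma\ge1.02$. Fix a regular time $t_0$ and a point, which we take to be $y=0$. Let $W_l,W_r$ be the one-sided limits of $\langle W\rangle(t_0)$ there. We assume for now that the Riemann problem $(W_l,W_r)$ has a solution without vacuum; Lemma 6.4 shows that this is always so. We choose $\mathcal K$ to contain a neighborhood of the range of this solution.

### 6.1. The construction

A front of family 1 or 3 is a shock or a short piece of a rarefaction curve. Its strength $\alpha$ satisfies $|\alpha|=|[p]|/\sqrt{c(W_-)}$, where $W_-$ is the left state, and is negative for shocks.

A front of family 2, called a *standing front*, is an arbitrary jump at rest. Its strength is the vector $\alpha=([s],[p],[u])$, and its *defect* is $([p],[u])$. Contact discontinuities are the standing fronts with zero defect.

A Riemann problem can be solved with a prescribed small defect in its middle wave. One intersects the two wave curves in the $(p,u)$-plane after translating one of them by the defect. The curves are transversal and of class $C^2$, so the solution is a $C^2$ function of the data and the defect.

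**Initial fronts.** Fix $\varepsilon>0$, to be chosen below. Take $R>0$ so that $\langle W\rangle(t_0)$ has total variation at most $\varepsilon$ on $(-R,0)\cup(0,R)$. Approximate it in $L^2(-R,R)$ by step functions $\Psi_n(t_0)$, constant outside $(-R,R)$. We require that they have the limits $W_l,W_r$ at $0$ and variation at most $\varepsilon$ away from $0$.

Solve each initial Riemann problem with zero defect. The waves issuing from $0$ are the *main fronts*:

- the *main shocks*, if there are any;
- the *main contact*, which we keep even if its jump is zero;
- the *fan fronts*, obtained by dividing each rarefaction into $n$ pieces with equal pressure jumps.

All other fronts are *small*. Small rarefactions are divided at birth into fronts of strength at most $1/n$. All initial fronts have generation $0$.

**Motion.** A rarefaction front moves with the characteristic speed of its left state. As in [CKV], a shock follows a shift, here the one given by Proposition 5.3. The shift is restarted whenever the states of the shock change. We use the ratios of Lemma 5.2, with a fixed $a_*$ for the main shocks.

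Fronts of family 1 thus move strictly to the left, and fronts of family 3 strictly to the right. We keep the fronts in an ordered list, and allow several of them to occupy the same point.

**Interactions.** Two fronts are *approaching* if the left one has the larger family index, or if both have the same family 1 or 3 and at least one is a shock. Adjacent fronts that are not approaching either separate or are both at rest.

When two adjacent approaching fronts are at the same point, we solve the Riemann problem between their outer states. The prescribed defect is that of the incoming standing front, or zero if there is none. Simultaneous interactions are processed one at a time. The outgoing waves are labelled by the following rules.

1. A main shock or the main contact continues as the outgoing wave of its family. The small incoming front ends, and the other outgoing waves are new.
2. In any other interaction between different families, both fronts continue.
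3. In any other interaction within a family, the front with the sign of the outgoing wave continues and the other ends. Of two shocks, one with the lower generation continues.
4. The remaining outgoing waves are new. Every new wave is small, and its generation is one more than the larger incoming generation.
5. A new wave of generation greater than $n$ is *frozen*: it is declared to be a standing front.

Fronts of zero strength, other than the main contact, are discarded. The use of generations to limit the number of fronts goes back to [Ri]; see also [Br].

### 6.2. Estimates

**Lemma 6.1 (Reflection).** *To first order in the strength $\alpha$ of the incoming wave, the following statements hold.*

1. *A 1-wave that hits a 1-shock from the right produces a 3-wave of strength at most $0.68|\alpha|$ in absolute value.*
2. *A wave of family 1 or 3 that hits a contact discontinuity produces two such waves, of total absolute strength at most $\sqrt2|\alpha|$.*

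*Proof.* Write the shock curve as $u=u_L-\Phi(p)$, where $\Phi=(p-p_L)/m$ and $m$ is the mass flux. Weak waves satisfy $[p]=\pm c[u]$. The reflection coefficient is therefore
$$\frac{|c\Phi'-1|}{c\Phi'+1},$$
evaluated behind the shock. Put $P=p/p_L$ and $\nu=(\gamma-1)/(\gamma+1)$. The shock relations are
$$m^2=\frac{(\gamma+1)p_L}{2v_L}(P+\nu),\qquad \frac v{v_L}=\frac{1+\nu P}{P+\nu}.$$
With $X=c/m$, they give
$$
X^2=\frac{(1+\nu)P}{1+\nu P}\in\Big[1,\frac{2\gamma}{\gamma-1}\Big),\qquad c\Phi'=\frac X2\Big(1+\frac{1+\nu}{P+\nu}\Big).
$$
The inequality $(1+\nu)X^2\le P+\nu$ is equivalent to $(P-1)^2\ge0$. Hence
$$\tfrac12\le c\Phi'\le\tfrac12(X+X^{-1})<5.1,$$
since $X^2\le102$. The first claim follows from $4.1/6.1<0.68$.

At a contact with sound speeds $c_\pm$, the two coefficients in our normalization are $|c_+-c_-|/(c_++c_-)$ and $2\sqrt{c_+c_-}/(c_++c_-)$. Their squares add up to one. $\square$

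**Lemma 6.2.** *There are $\varepsilon>0$, $\vartheta>1$ and $C$, depending only on $W_l,W_r,\gamma$ and $\mathcal K$, such that the following holds for large $n$. The construction defines a $\mathcal K$-valued function $\Psi_n$ up to time $T$, with finitely many interactions, and:*

1. *the total strength of the fronts is at most $C$;*
2. *every rarefaction front has strength at most $C/n$, and the sum of the norms of the defects is at most $C\vartheta^{-n}$;*
3. *there is a piecewise constant weight $\mathbf a(t,y)\in[C^{-1},C]$ that jumps in space only at shocks, by the ratios of Lemma 5.2, and does not increase at interaction times.*

*Proof.* *Step 1: the functional.* Assign a number $b$ to each small front on the left of the main contact as follows. If the front is on the left of a main 1-shock, put $b=K_1$. Otherwise, let $n\varphi$ be the number of fan fronts of family 1 on its right, and put
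$$
b=1,\qquad b=\varepsilon_0e^{K_1\varphi},\qquad b=1.45\,e^{K_1\varphi}
$$
for the families 1, 2, 3 respectively. Use the mirror image of this rule on the right of the main contact.

Give each small front the weighted strength $\hat\alpha=b\,\vartheta^{\rm gen}|\alpha|$, where gen is its generation. Define
$$
\Upsilon_1=\sum\hat\alpha,\qquad\Upsilon_2=\sum_{\text{approaching}}\hat\alpha\hat\alpha',\qquad\Upsilon=\Upsilon_1+K_2\Upsilon_2,
$$
where the sums involve small fronts only. The constants are chosen in this order: $\vartheta-1$ and $\varepsilon_0$ small, $K_1$ large, $K_2$ large, and finally $\varepsilon$ and $1/n$ small. Below, $o(1)$ refers to the last choice.

We argue by induction on the interactions, with three hypotheses:

- $\Upsilon\le\Upsilon(t_0)\le C\varepsilon$;
- no fan front has more than twice its initial strength;
- each state is within $C\varepsilon$ of the state that occupies the same place among the main fronts in the discretized Riemann solution.

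Suppose that no main shock or main contact takes part in an interaction. Then the outgoing strength of each family differs from the sum of the incoming strengths of that family by $O(|\alpha||\alpha'|)$. This is Glimm's estimate. It holds with defects too, because the solution map is $C^2$ and reproduces the incoming front when the other one vanishes.

Define the *amount* $\mathcal I$ of an interaction as follows. It is $|\alpha|$ if a small front $\alpha$ hits a main shock or the main contact. Among the remaining cases, it is $\min(|\alpha|,|\alpha'|)$ if a shock meets a rarefaction of its own family, and $|\alpha||\alpha'|$ otherwise.

*Step 2: decrease of the functional.* By symmetry we consider only interactions on the left half. The numbers $b$ of the fronts that do not take part never increase. Freezing multiplies the strength of a wave by at most a constant. In cases (a) to (d) it therefore does not increase the weighted strength, if $\varepsilon_0$ is small.

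(a) A 1-wave hits the main 1-shock from the right. By Lemma 6.1, the outgoing small fronts have weighted strength at most $\vartheta(0.68\cdot1.45+C\varepsilon_0+o(1))\hat\alpha$.

(b) A 3-wave hits the main contact. The outgoing weighted strength is at most $\vartheta(\sqrt2/1.45+o(1))\hat\alpha$.

The factors in (a) and (b) are less than one for suitable $\vartheta$ and $\varepsilon_0$.

(c) A front hits the main 1-shock from the left. The outgoing weighted strength is at most $C\hat\alpha/K_1$, with $C$ independent of $K_1$.

(d) A front of family 2 or 3 crosses a fan front. Its number $b$ is multiplied by $e^{-K_1/n}$. Its strength changes by $O(|\alpha|/n)$, and the new waves have the same size. For $n\ge K_1$,
$$
\Delta\Upsilon_1\le-\Big(\frac{\varepsilon_0K_1}2-C\Big)e^{K_1\varphi}\vartheta^{\rm gen}\frac{|\alpha|}n ,
$$
again with $C$ independent of $K_1$. We fix $K_1$ so that (c) and (d) give a strict decrease.

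(e) A small 1-shock meets a fan front. The shock loses at least $(1-o(1))\mathcal I$ of its strength. The new waves have size $O(|\alpha||\alpha'|)=o(\mathcal I)$.

In cases (a) to (e), $\Delta\Upsilon_1\le-C^{-1}\mathcal I$, and the weighted strength created is at most $C|\Delta\Upsilon_1|$. Hence $K_2\Delta\Upsilon_2\le CK_2\Upsilon_1|\Delta\Upsilon_1|\le\frac12|\Delta\Upsilon_1|$.

(f) Two small fronts meet. The generation factor of a new wave is at most $\vartheta$ times the product of the two incoming factors. Hence
$$\Delta\Upsilon_1\le C\hat\alpha\hat\alpha',\qquad \Delta\Upsilon_2\le-(1-C\Upsilon_1)\hat\alpha\hat\alpha'.$$
When a shock meets a rarefaction of its own family, $\Upsilon_1$ loses an additional $C^{-1}\mathcal I$.

For $K_2$ large, we conclude that in all cases
$$
\Delta\Upsilon\le-C^{-1}\mathcal I,\qquad\text{and therefore}\qquad\sum\mathcal I\le C\varepsilon. \tag{6.1}
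$$

*Step 3: states, rarefactions and defects.* An interaction changes the jump vector of a main front by at most $C\mathcal I$. Here a fan front that has ended is regarded as having zero jump. Every state is the leftmost state plus a sum of jumps. So (6.1) recovers the hypothesis on the states, and claim 1 follows.

A continuing rarefaction front does not grow when it meets a shock of its own family. When it crosses a front $\alpha'$ of another family, its strength is multiplied by at most $1+C|\alpha'|$.

Consider the total strength of the small fronts of other families that approach a given rarefaction front. At each crossing it drops by $|\alpha'|$. Apart from this, it increases by at most $C\mathcal I$ per interaction. By (6.1), the small fronts that the given front crosses have total strength $O(\varepsilon)$.

A fan front therefore grows by a factor of at most $e^{C\varepsilon}\le2$, which closes the induction. A small rarefaction front can also cross each fan front once, so it grows by a bounded factor.

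Only fronts of generation greater than $n$ carry defects. Their total strength is at most $C\vartheta^{-n}\Upsilon$. This proves claim 2.

*Step 4: finitely many interactions.* Two given fronts interact at most once. By induction, each generation is finite. In particular the number $n_1$ of moving fronts is finite, since they have generation at most $n$.

A front of generation greater than $n+1$ is born when a moving front meets a standing parent of the preceding generation. After that, this moving front approaches neither the child nor any of the child's standing descendants. Each moving front thus occurs at most once in such a line of descent. All generations are therefore at most $n+1+n_1$.

*Step 5: the weight.* Let $\mathbf a(t,y)$ be $e^{K_3\Upsilon(t)}$ times a product over the shocks to the left of $y$. The factor for a 1-shock is its ratio, and the factor for a 3-shock is the reciprocal of its ratio. For small $\varepsilon$, Lemma 5.2 applies to all shocks, and the product is bounded above and below.

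At an interaction, the logarithm of the product does not change on the left of the interaction point. On the right it changes by at most $C\mathcal I$, by the interaction estimates above. By (6.1), $\mathbf a$ does not increase if $K_3$ is large. $\square$

### 6.3. Propagation of regularity

**Proposition 6.3.** *Let $J_t=\{|y|<R-\Lambda(t-t_0)\}$. For every $t\in[t_0,T)$ such that $J_t$ is nonempty,*
$$\langle s\rangle(t)=s(\langle W\rangle(t))\ \text{ on }J_t,\qquad \operatorname{TV}(\langle W\rangle(t);J_t)\le C.$$

*Proof.* Between two interaction times the moving fronts are disjoint from all other fronts. Several standing fronts may coincide, and we then treat them as one jump. Consider
$$
\partial_t\big(\mathbf a\langle H(W|\Psi_n)\rangle\big)+\partial_y\big(\mathbf a\langle Q(W|\Psi_n)\rangle\big).
$$
This distribution is nonpositive away from the fronts. It is nonpositive near a shock by Proposition 5.3. Near the other fronts it is bounded by (5.2) and Lemma 5.1. By Lemma 6.2, the total production per unit time is at most $C(n^{-1}+\vartheta^{-n})$.

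Integrate over the trapezoid formed by the intervals $J_t$. The lateral boundaries contribute with a favorable sign, because $|Q|\le\Lambda H$. At an interaction time, $\Psi_n$ is continuous in $L^1_{\rm loc}$, $\mathbf a$ does not increase, and $\langle s\rangle$ does not decrease. Therefore
$$
\int_{J_t}\langle H(W|\Psi_n)\rangle(t)\,dy\le C\int_{J_{t_0}}\langle H(W|\Psi_n)\rangle(t_0)\,dy+C(t-t_0)(n^{-1}+\vartheta^{-n}). \tag{6.2}
$$

Since $t_0$ is regular, (5.1) shows that the right-hand side tends to zero as $n\to\infty$. Both terms in (5.1) are nonnegative. So $\langle s\rangle(t)=s(\langle W\rangle(t))$ on $J_t$, and $\Psi_n(t)\to\langle W\rangle(t)$ in $L^2(J_t)$. The bound on the variation follows from Lemma 6.2. $\square$

**Lemma 6.4.** *At a regular time, no jump of $\langle W\rangle$ generates a vacuum.*

*Proof.* Suppose that the jump $(W_l,W_r)$ at $y=0$ does. This means that
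$$u_r-u_l\ge\frac2{\gamma-1}(c_lv_l+c_rv_r).$$
Fix $p_*$ with $0<p_*<\min_{\mathcal K_0}p$. Connect $W_l$ to $W_r$ by a 1-rarefaction down to the pressure $p_*$, a standing jump, and a 3-rarefaction starting from the pressure $p_*$. The standing jump has $[p]=0$ and $[u]>0$. Enlarge $\mathcal K$ to contain these waves, and divide each rarefaction into $n$ fronts.

Take the weight $1$. At the standing jump,
$$D(W,W,0)=-(p-p_*)[u]\le0\qquad\text{for }W\in\mathcal K_0 .$$
So (6.2) holds for this comparison function and every $R$. At $t=t_0+R/(2\Lambda)$, its right-hand side is $o(R)+CR/n$ as $R\to0$.

At that time, however, $\Psi_n$ has pressure $p_*$ on an interval of length at least $R/C$ inside $J_t$. There $\langle H(W|\Psi_n)\rangle\ge1/C$. This is a contradiction for large $n$ and small $R$. $\square$

## 7. Strong convergence for large data

We can now state the main result.

**Theorem 7.1 (Strong convergence).** *Let $\gamma\ge1.02$ and $U_0\in BV(I)$. Let $U_h$ be solutions of (Scheme S) on $[0,T]$, of any fixed degree $k\ge0$, or more generally any admissible family. Assume that the $U_h$ take values in a fixed compact subset of $\Omega$, and that $U_h(0)\to U_0$ in $L^1(I)$.*

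*Then every sequence $h\to0$ has a subsequence for which there are a time $T^*\in(0,T]$ and an entropy solution $U$ of (2.1) on $[0,T^*)$, with initial data $U_0$, such that:*

1. *for every $T'<T^*$ and $1\le p<\infty$,*
$$\sup_{t\le T'}\operatorname{TV}(U(t))<\infty,\qquad \sup_{t\le T'}\|U_h(t)-U(t)\|_{L^p(I)}\longrightarrow0;$$
2. *$T^*\ge\min\{T,T_0\}$, where $T_0>0$ depends only on $U_0$, $\gamma$ and the compact set;*
3. *if $T^*<T$, then $\limsup_{t\uparrow T^*}\operatorname{TV}(U(t))=\infty$.*

*Proof.* Take the subsequence of Section 4.1, and let $t_0$ be a regular time. By Lemma 6.4, Proposition 6.3 applies around every point, with constants $R,\Lambda,C$ that depend on the point. Finitely many of the corresponding intervals of radius $R/2$ cover a period. Hence all times in an interval $[t_0,t_0+T_0)\cap[0,T)$ are regular, with a uniform bound on the variation. The number $T_0>0$ depends only on $\langle W\rangle(t_0)$, $\gamma$ and $\mathcal K_0$.

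Let $T^*$ be the supremum of the times $t$ such that all times in $[0,t]$ are regular and the variation of $\langle W\rangle$ over a period is bounded on $[0,t]$. Taking $t_0=0$ proves claim 2.

Suppose that $T^*<T$ and that the variation is bounded on $[0,T^*)$. By Helly's theorem and weak continuity, $\langle W\rangle(t)\to\langle W\rangle(T^*)$ strongly as $t\uparrow T^*$, and the limit is in $BV_{\rm loc}$. Since $\langle s\rangle$ is nondecreasing in time,
$$\langle s\rangle(T^*)\ge\lim_{t\uparrow T^*}s(\langle W\rangle(t))=s(\langle W\rangle(T^*)).$$
So $T^*$ is regular. The first paragraph then contradicts the definition of $T^*$. Thus the variation is unbounded if $T^*<T$.

On $[0,T^*)$, strict concavity of $s$ shows that the Young measure is a Dirac mass. Hence $W_h\to\langle W\rangle$ in $L^1_{\rm loc}$. The changes of variables are uniformly bi-Lipschitz and converge locally uniformly. Therefore $U_h$ converges in $L^1_{\rm loc}([0,T^*)\times I)$ to a function $U$, whose variation at each time is comparable to that of $\langle W\rangle$. This proves claim 3. Passing to the limit in (A1) shows that $U$ is an entropy solution with data $U_0$.

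It remains to show that the convergence is uniform in time. The equation and the bound on the variation give $U\in C([0,T^*);L^1(I))$. By (A1), $U_h(t)\rightharpoonup U(t)$ locally uniformly in $t$. The functions $t\mapsto\int_I\eta(U_h(t))$ are nonincreasing. They converge at $t=0$ and almost everywhere to the continuous function $\int_I\eta(U(t))$, and hence they converge locally uniformly. Strict convexity of $\eta$ now gives convergence in $C([0,T'];L^2(I))$. The uniform bound gives it for every finite $p$. $\square$

**Corollary 7.2.** *Under the hypotheses of Theorem 7.1, the whole family converges to $\tilde U$ in $C([0,T'];L^p(I))$, for every $T'<T$, in each of the following cases.*

1. *$\tilde U\in L^\infty(0,T;BV)$ is an entropy solution with data $U_0$, and it is unique in this class on every subinterval $[0,T']$.*
2. *$U_0$ is piecewise constant, $\tilde U$ is obtained by solving the Riemann problems at its jumps, and waves from different jumps do not meet before time $T$.*

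*Proof.* In the first case, every subsequential limit equals $\tilde U$ on $[0,T^*)$. Claim 3 of the theorem then gives $T^*=T$.

In the second case we work in mass coordinates. Suppose that the limit equals the exact solution at a time $t_0<T^*$. Near any point and for a short time, the exact solution is a Riemann solution, or it contains at most a single wave. Use only these waves to build $\Psi_n$, so that no interaction occurs.

By (6.2), the limit coincides locally with the exact solution, except that its shocks may lie on other Lipschitz curves. The limit is a weak solution, so the Rankine–Hugoniot conditions identify these curves. The set of times up to which the two solutions agree is therefore open and closed. We conclude as in the first case. $\square$

**Remark 7.3.** Uniqueness of BV solutions is a question about (2.1) alone, and we do not prove it in general. For known results, see [BD] for small data, [CFL] for Riemann solutions and piecewise Lipschitz solutions of large oscillation, and [Le] for large BV data under a linearized stability condition.

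## 8. Concluding remarks

We have shown that the Operator DG method, supplemented by a saturated damping term, converges strongly for the full Euler equations with large BV data under a uniform bound on the numerical states. Shocks, contact discontinuities and rarefaction waves may have any strength and may interact. The additional term is invisible to smooth solutions. Its Lipschitz constant is of order $\delta/\kappa$, which may be allowed to grow as slowly as one wishes. The convergence proof uses only Definition 2.2, so it also applies to other approximations with those properties.

Several questions remain open. The bound on the numerical states is assumed, and the analysis is semi-discrete. The proof gives no rate for discontinuous solutions, and we have not tested the scheme numerically. We do not know whether the theorem holds for $\beta=0$, because the choice of scale in Lemma 4.1 relies on the additional dissipation. Finally, Theorem 7.1 says nothing beyond a time at which the variation of the limit blows up.
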